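\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\gon}{gon}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\mult}{mult}
\def\Im{\operatorname{Im}}
\def\Re{\operatorname{Re}}
\def\P{\mathbb{P}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\F{\mathbb{F}}
\def\H{\mathbb{H}}
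\def\cF{\mathcal{F}}
\def\eps{\varepsilon}

\title{A sublinear bound in the geometric Frey--Mazur theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $E_1,E_2$ be non-isotrivial elliptic curves over the function field of a complex curve of gonality $n$. Bakker and Tsimerman showed that an isomorphism $E_1[p]\cong E_2[p]$ forces the curves to be isogenous once the prime $p$ is large in terms of $n$. We prove that $p>C_\eps n^{5/6+\eps}$ suffices, and that the isomorphism is then induced by an isogeny. No exponent below $1/2$ is possible. We reach the exponent $1/2+\eps$ when the degrees of the two $j$-invariants differ by a factor of at least $5/2$.
\end{abstract}
\maketitle

\section{Introduction}

The Frey--Mazur conjecture, which goes back to a question in \cite{mazur}, predicts that two elliptic curves over $\Q$ with isomorphic $p$-torsion are isogenous once $p$ is large. Over number fields one hopes for a bound in terms of the degree alone. Bakker and Tsimerman \cite{BT} proved the analogue for non-isotrivial elliptic curves over the function field of a complex curve $B$. The degree is replaced by the gonality $n$ of $B$, the least degree of a nonconstant map $B\to\P^1$, and their theorem holds for all $p$ larger than an unspecified constant $M_n$.

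Later work has widened the scope of the theorem, with constants depending on the genus instead of the gonality. Composite levels are treated by Bakker, Cojocaru and Saia \cite[Appendix]{CS}, and semistable curves in any characteristic by Sajadi \cite{sajadi}. These papers do not estimate $M_n$. Our main result is that it grows more slowly than $n$:

\begin{theorem}\label{main}
For every $\eps>0$ there is a constant $C_\eps$ with the following property. Let $B$ be a smooth projective curve of gonality $n$ over an algebraically closed field $k$ of characteristic $0$, and let $E_1,E_2$ be non-isotrivial elliptic curves over $k(B)$. For any prime
\[p>C_\eps\, n^{5/6+\eps},\]
every isomorphism of Galois modules $E_1[p]\to E_2[p]$ is the restriction of an isogeny defined over $k(B)$.
\end{theorem}

Quadratic twists show that $M_n\gg n^{1/2}$ (Remark \ref{lower}). We expect $n^{1/2}$ to be the true order of magnitude, but we have not been able to prove this. We do come within $n^\eps$ of it when the two curves have sufficiently different heights:

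\begin{theorem}\label{main2}
With $B,E_1,E_2$ as above, suppose that $\deg j(E_2)\le\frac25\deg j(E_1)$. Then $E_1[p]\not\cong E_2[p]$ for all primes $p>C_\eps\,n^{1/2+\eps}$.
\end{theorem}

Pairs of elliptic curves with a projective isomorphism of their $p$-torsion are parametrized by a surface $Z(p)$. The loci where the isomorphism comes from a cyclic isogeny are its Hecke curves. The geometric form of Theorem \ref{main} is:

\begin{theorem}\label{geometric}
Every irreducible curve in $Z(p)$ other than a Hecke curve has gonality $\gg_\eps p^{6/5-\eps}$.
\end{theorem}

Since $X_0(p)$ has gonality at most $p+1$, Theorem \ref{main} applies in a range where the representations may be reducible. Thus congruences between non-isogenous curves first appear at a higher gonality than $p$-isogenies do. For large $p$ this determines exactly the gonality at which the mod $p$ monodromy of a product of elliptic curves can first fail to be maximal (Corollary \ref{surjective}).

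The proof runs as follows. Away from the cusps, $Z(p)$ is made of about $p^3$ boxes labelled by elements $\psi\in\PGL_2(\F_p)$. Moving along a path changes the label to $\gamma_2\psi\gamma_1^{-1}$, with $\gamma_1,\gamma_2\in\PSL_2(\Z)$. Using the map to $\P^1$, we cut $B$ into pieces of area about $n$ which a random geodesic of length $O(\log p)$ rarely leaves. There are about $e^R$ essentially different geodesics of length $R$ from a given point. When $e^R$ is a little larger than $n$, many of them must therefore end in the same box. Three such geodesics give two triples of integer matrices whose invariants agree modulo $p$. A count of triples shows that this behavior can occur in only about $n^5/p^3$ boxes. On the other hand, we show that a curve along which $E_1$ and $E_2$ are not isogenous cannot be concentrated in much fewer than $p^3$ boxes. Hence $n^5$ is at least about $p^6$.

Several of the steps adapt known ideas. The degree bound of Proposition \ref{degree} extends to correspondences an argument with the Eichler--Shimura relation that is used to study automorphisms of modular curves \cite{KM,DLM}; see also \cite{CU} for correspondences commuting with Hecke operators. The cutting procedure is a conformal version of the planar separator method \cite{LT,HP}, and is close in spirit to \cite{korevaar}. The count of triples rests on a bound of Venkov and Pall familiar from Linnik's method \cite{ELMV}. From \cite{BT} we use only basic facts about the hyperbolic metric of $X(p)$.

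\subsection{Outline of the paper}
Section \ref{modularsect} describes $Z(p)$, treats isogenous pairs, and bounds the degree of the remaining curves from below. In Section \ref{hyper} we cut up $B$ and study its geodesics. Section \ref{volest} shows that $B$ is spread out in $Z(p)$, and Section \ref{multsect} counts the boxes joined by many short paths. The theorems are proved in Section \ref{mainsect}.

\subsection{Notation and conventions}
The prime $p$ is the asymptotic parameter and is always taken sufficiently large. We write $f\ll g$ for $f=O(g)$, and $f\lesssim g$ for $f\le p^{o(1)}g$. All estimates are uniform in $B,E_1,E_2$, but may depend on a fixed $0<\eps\le1/100$. We put
\[L=(\log p)^3,\qquad \Gamma=\PSL_2(\Z),\qquad G=\PGL_2(\F_p),\qquad G_0=\PSL_2(\F_p).\]

The upper half-plane $\H$ has curvature $-1$, distance $d$ and area form $\omega$. Let $\cF$ be the usual fundamental domain of $\Gamma$, and let $\hgt(z)=\max_{\gamma\in\Gamma}\Im\gamma z$. Let $D(r)$ be the disk of radius $r$ about $z_0=2i$, and fix a closed disk $D$ about $z_0$, of radius less than $1/2$, in the interior of $\cF$. Set
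\[S(R)=\{\gamma\in\Gamma\mid d(z_0,\gamma z_0)\le R\}.\]
Then $|S(R)|\asymp e^R$, and the elements of $S(R)$ have entries $O(e^{R/2})$. As the translates of $D$ are disjoint, any disk of radius $R$ contains $O(e^R)$ points of $\Gamma z_0$.

\section{Modular curves}\label{modularsect}

\subsection{The diagonal quotient surface}\label{setup}
As in \cite{BT}, let $Y(p)$ parametrize elliptic curves with a basis of the $p$-torsion up to scaling, and let $X(p)$ be its compactification. Analytically $Y(p)=\Gamma\backslash(\H\times G)$. It has two components, each isomorphic to $\Gamma(p)\backslash\H$. The group $G$ acts on the right, and $Z(p)=(X(p)\times X(p))/G$. The complement of the cusps in $Z(p)$ is the quotient of $\H\times\H\times G$ by the action
\begin{equation}\label{action}
(\gamma,\gamma')\cdot(z,z',\psi)=(\gamma z,\gamma'z',\gamma'\psi\gamma^{-1})
\end{equation}
of $\Gamma\times\Gamma$.

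By the Lefschetz principle we may take $k=\C$. Until the end of Section \ref{volest} we fix $B,E_1,E_2$ as in Theorem \ref{main}, together with an isomorphism $\varphi:E_1[p]\to E_2[p]$. We write $j_i=j(E_i)$ and number the curves so that $\deg j_2\le\deg j_1$.

The resulting map $B\to Z(p)$ lands in the component given by one coset $\Psi$ of $G_0$ in $G$. The image of almost every $b\in B$ has a unique representative
\[(\tau_1(b),\tau_2(b),\psi(b))\in\cF\times\cF\times\Psi.\]
We call $\psi(b)$ the \emph{label} of $b$. We say that $b$ is \emph{thick} if $\Im\tau_1(b)$ and $\Im\tau_2(b)$ are both at most $L$.

This component of $Z(p)$ is $(X\times X')/G_0$, where $X$ and $X'$ are the components of $X(p)$ given by $G_0$ and $\Psi$. Let $C\subset X\times X'$ be the reduced preimage of the image of $B$, and let $h_1,h_2$ be its degrees over $X,X'$. These are also the degrees of $j_1,j_2$ on the image of $B$, so $h_2\le h_1$.

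\subsection{The spectral gap}
By Kim and Sarnak \cite[Appendix 2]{kim}, the spectrum of the Laplacian on the orthogonal complement of the constants in $L^2(\Gamma(p)\backslash\H)$ lies in $[\frac14-(\frac7{64})^2,\infty)$. We also use Abramovich's bound \cite{abramovich}: the modular curve of a congruence subgroup $\Gamma'\subset\Gamma$, and hence any curve dominating it, has gonality at least
\begin{equation}\label{abr}
\tfrac{7}{800}\,[\Gamma:\Gamma'].
\end{equation}
Norms of functions on $\Psi$ are taken with respect to counting measure.

\begin{lemma}\label{mixing}
\leavevmode
\begin{enumerate}
\item[(a)] If $R\ge10\log p$, each fiber of $S(R)\to G_0$ has $O(e^R/p^3)$ elements.
\item[(b)] For $R,R'\ge0$ and nonnegative functions $F,F'$ on $\Psi$,
\[\sum_{\substack{\gamma\in S(R)\\ \gamma'\in S(R')}}\sum_{\psi\in\Psi}F(\psi)F'(\gamma'\psi\gamma^{-1})\ll\frac{e^{R+R'}}{p^3}\|F\|_1\|F'\|_1+e^{\frac{39}{64}(R+R')}\|F\|_2\|F'\|_2.\]
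\end{enumerate}
\end{lemma}

\begin{proof}
Let $c_R(\gamma)$ be the proportion of pairs $(z,z')\in D\times D$ with $d(z,\gamma z')\le R+1$. Then $c_R=1$ on $S(R)$ and $\sum c_R(\gamma)\ll e^R$.

Identify $\ell^2(G_0)$ with the functions on $\Gamma(p)\backslash\H$ that are constant on each translate of $D$ and zero elsewhere. Up to a fixed factor, convolution with $c_R$ is the compression to this subspace of the operator that integrates over disks of radius $R+1$. By the Kim--Sarnak bound, the spherical functions occurring in the complement of the constants are $O(e^{-25r/64})$ at distance $r$. Hence $\sum c_R(\gamma)\gamma$ has norm $O(e^{39R/64})$ in every unitary representation of $G_0$ without invariant vectors.

Both claims follow by separating off the constant functions. In (b), note that these are the only invariants of either the left or the right action of $G_0$ on $\Psi$.
\end{proof}

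\subsection{Isogenous pairs}

\begin{lemma}\label{isogenous}
Suppose $E_1$ and $E_2$ are geometrically isogenous and $n<\frac{7}{3200}p(p-1)$. Then $\varphi$ is the restriction of an isogeny defined over $\C(B)$.
\end{lemma}

\begin{proof}
The geometric homomorphisms $E_1\to E_2$ are the multiples of one cyclic isogeny $\lambda$, on which Galois acts through a character $\chi$ with values $\pm1$. Let $\Gamma'\subset\Gamma$ be generated by $\Gamma(p^2)$ and the projective monodromy group of $E_1$. By \eqref{abr}, its index is less than $p(p-1)/4$.

If $p^2\mid\deg\lambda$, then $\Gamma'$ lies in a conjugate of $\Gamma_0(p^2)$, whose index is too large. Suppose $p$ divides $\deg\lambda$ exactly once. In suitable bases of the $p$-adic Tate modules, each loop acts on $E_1$ by some $\left(\begin{smallmatrix}a&b\\pc&d\end{smallmatrix}\right)$ and on $E_2$ by $\pm\left(\begin{smallmatrix}a&pb\\c&d\end{smallmatrix}\right)$. It is scalar on $E_1[p]$ if it is scalar on $E_2[p]$, so $\Gamma'$ contains no $\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)$ with $p\nmid b$. Then $\Gamma'$ has index at least $p$ in $\Gamma_0(p)$, which is again too large.

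Thus $\lambda$ is invertible on $p$-torsion, and $\lambda^{-1}\varphi$ commutes with the monodromy up to the sign $\chi$. If it were not scalar, the image of $\Gamma'$ in $G_0$ would have order at most $2(p+1)$, and so index at least $p(p-1)/4$. It is therefore scalar, and $\chi=1$.
\end{proof}

\begin{remark}\label{lower}
Let $B$ be the modular curve of the normalizer of a split Cartan subgroup, so that $n\le p(p+1)/2$, and let $E$ have the tautological $j$-invariant. The normalizer has a quadratic character $\chi$, and the matrix $\mathrm{diag}(1,-1)$ identifies $E[p]$ with $E[p]\otimes\chi$. The twist of $E$ by $\chi$ is not isogenous to $E$ over $\C(B)$. This well-known construction (see \cite{CF}) shows that $M_n\gg n^{1/2}$.
\end{remark}

\subsection{Hecke operators}
The curve $X(p)$ is defined over $\Q$ and has good reduction at $2$. Its Hecke correspondence $T=T_2$ is symmetric of degree $3$, preserves the set of cusps, and is \'etale over $Y(p)$. Fix an automorphism $\sigma$ of $\C$ inducing a Frobenius element at $2$, and let $\Phi$ be its action on the $3$-adic Tate module of $J=\operatorname{Pic}^0X(p)$. The diamond operators are trivial on $X(p)$, so the Eichler--Shimura relation \cite[Chapter 7]{shimura} reads $T=\Phi+2\Phi^{-1}$.

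\begin{prop}\label{degree}
If $E_1$ and $E_2$ are not geometrically isogenous, then $h_1\gg p^3$.
\end{prop}

\begin{proof}
By \eqref{abr} it is enough to produce an isogeny when $44h_1<\gon X$. Regard $C$ as a correspondence on $X(p)$, and let $C_m=\sigma^m(C)$ for $m\in\Z$. If $C$ acts on the Tate module by $\theta$, then $C_m$ acts by $\theta_m=\Phi^m\theta\Phi^{-m}$. Substituting $T=\Phi+2\Phi^{-1}$ and expanding gives
\[T(\theta_1+\theta_{-1})T+4\theta=T^2\theta+\theta T^2+2\theta_2+2\theta_{-2}.\]
Hence the effective correspondences
\begin{align*}
A&=T\circ(C_1+C_{-1})\circ T+4C,\\
A'&=T^2\circ C+C\circ T^2+2C_2+2C_{-2}
\end{align*}
induce the same endomorphism of $J$. For $x,x'$ in the same component of $X(p)$, the divisors $A(x)+A'(x')$ and $A'(x)+A(x')$ are then linearly equivalent. They have degree at most $44h_1$, so they are equal, and $A(x)-A'(x)$ is locally constant in $x$. Neither correspondence contains a fiber of either projection, so $A=A'$.

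For a correspondence $W$ containing no fibers, let $\Sigma(W)$ be the finite set of $x\in Y(p)$ over which the normalization of $W$ has a point that is ramified for the first projection, or is sent to a cusp by the second. The properties of $T$ give
\[\Sigma(T\circ W)=\Sigma(W),\qquad\Sigma(W\circ T)=T\Sigma(W).\]
The sets $\Sigma_m=\Sigma(C_m)$ all have the same size. From $A=A'$ and its conjugates we get
\[T^2\Sigma_m\subset T\Sigma_{m+1}\cup T\Sigma_{m-1}\cup\Sigma_m.\]
By induction $T^r\Sigma_0\subset\bigcup_{|m|\le r}(\Sigma_m\cup T\Sigma_m)$, so $|T^r\Sigma_0|$ grows at most linearly in $r$. However, an elliptic curve has $3\cdot2^{r-1}$ cyclic subgroups of order $2^r$, and only $O(r)$ of them can have the same quotient, because there are $O(r)$ endomorphisms of degree $4^r$. Thus $\Sigma_0$ is empty.

The same argument applies with the two projections exchanged. After removing cusps, a component of the normalization of $C$ is therefore a finite \'etale cover of $\Gamma(p)\backslash\H$ under both projections. It lifts to the graph of an element of $\PSL_2(\R)$ commensurating $\Gamma$. Such an element lies in $\PGL_2(\Q)$, and gives the isogeny.
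\end{proof}

\section{Hyperbolic properties of the base}\label{hyper}

Throughout this section we assume $n\le p^{2-\eps}$. Fix a map $f:B\to\P^1$ of degree $n$. Remove finitely many points of $B$, so that $f$ is finite-valued and both period maps are local biholomorphisms. Pulling back the metric of $\H$ by the period maps gives two metrics on $B$, with area forms $\omega_i$ of total area $\frac\pi3\deg j_i$. Lengths, areas and geodesics on $B$ refer to the first metric. Let $\mu=\omega_1/\vol(B)$.

\subsection{Cutting the base}

\begin{lemma}\label{cut}
One can cut $B$ along arcs of total length $O(\vol(B)/\sqrt L)$ into finitely many open \emph{pieces}, not necessarily connected, each of area at most $Ln$.
\end{lemma}

\begin{proof}
Let $g^2$ be the density of $f_*\omega_1$ with respect to Lebesgue measure on $\C$. Suppose an open set $V\subset\C$ has mass $m>0$ for this measure. Let $r_0>0$ be the infimum of the radii of Euclidean disks containing at least $1/100$ of the mass of $V$, and choose such a disk of radius $r<2r_0$. The concentric disk of radius $2r$ is covered by $36$ disks of radius $r/2$, so it contains at most $36/100$ of the mass.

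By Cauchy--Schwarz, the integral of $g$ over the part of $V$ between the two circles is $O(r\sqrt m)$. Some intermediate circle $c$ therefore has $\int_{c\cap V}g\,|dz|\ll\sqrt m$. By Cauchy--Schwarz on the fibers of $f$, the preimage of $c\cap V$ has length $O(\sqrt{nm})$. The circle divides $V$ into two open sets, each of mass at most $0.99m$.

Start with $V=\C$ and repeat until every set has mass at most $Ln$. For $i\ge0$ put $m_i=Ln/0.99^i$. The sets in this process with mass in $(m_i,m_{i+1}]$ are disjoint, so the cuts made in them have total length $O(\vol(B)\sqrt{n/m_i})$. Sum over $i$, and take as pieces the preimages of the final sets.
\end{proof}

\subsection{Random geodesics}
A geodesic on $B$ can be continued as long as its image in $\Gamma\backslash\H$ avoids a certain finite set. The geodesic flow is therefore defined almost everywhere for all time, and it preserves Liouville measure.

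\begin{definition*}
Let $1\le R\le10\log p$. Choose $b\in B$ according to $\mu$, and then a point uniformly in the disk of radius $R$ about $\tau_1(b)$. Lift the geodesic from $\tau_1(b)$ to this point to a geodesic on $B$ starting at $b$. We call the result a \emph{random $R$-path}, and denote its endpoint by $b'$.
\end{definition*}

Equivalently, we flow a Liouville-distributed unit vector for an independent random time in $[0,R]$. In particular $b'$ has law $\mu$, and the law of the path is invariant under reversal.

Continuing $\tau_1,\tau_2$ analytically along the path gives two paths $\ell_1,\ell_2$ in $\H$. Define $\gamma_i\in\Gamma$ by requiring that $\ell_i$ end in $\gamma_i^{-1}\cF$. By \eqref{action},
\begin{equation}\label{label}
\psi(b')=\gamma_2\,\psi(b)\,\gamma_1^{-1}.
\end{equation}
Let $\gamma\in\Gamma$ and let $W\subset B$ be measurable. If $\gamma_1=\gamma$ and $b'\in W$, then $\ell_1$ ends in $\gamma^{-1}\tau_1(W)$. Hence
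\begin{equation}\label{spread}
\Pr(\gamma_1=\gamma,\ b'\in W\mid b)\ll e^{-R}\min(1,\vol W).
\end{equation}
Now let $W\subset\Gamma\backslash\H$. By invariance of Liouville measure and Cauchy--Schwarz, the expected length of the part of $\ell_i$ lying over $W$ is at most
\begin{equation}\label{length}
R\int_{\tau_i\in W}\Big(\frac{\omega_i}{\omega_1}\Big)^{1/2}d\mu\le R\,\Big(\frac{\deg j_i}{\deg j_1}\cdot\frac{\vol W}{\vol\cF}\Big)^{1/2}.
\end{equation}

Call the path \emph{tame} if it stays in one piece and each $\ell_i$ has length less than $\log2$ in the region $\hgt\ge L/2$. A random $R$-path is tame with probability $1-o(1)$. Indeed, the probability of meeting a cut is $O(R/\sqrt L)$ by Crofton's formula and Lemma \ref{cut}, and \eqref{length} gives the same bound for the failure of the second condition.

On a tame path, $\ell_i$ stays below height $2L$ if it starts at height at most $L$. It stays above height $L/2$ if it starts above height $L$.

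\subsection{Typical points}
For a piece $P$, let $a_P(\psi)$ be the area of the set of thick points of $P$ with label $\psi$. Put $\Psi_P=\{\psi\mid a_P(\psi)\ge p^{-\eps}\}$, so that
\begin{equation}\label{small}
|\Psi_P|\le Lnp^\eps.
\end{equation}
A point $b\in P$ is \emph{typical} if it is thick and $\psi(b)\in\Psi_P$.

\begin{lemma}\label{typical}
The typical points have $\mu$-measure $1-o(1)$.
\end{lemma}

\begin{proof}
We first show that most points are thick. The set where $\Im\tau_1>L$ has measure $O(1/L)$. Suppose $b\in P$ has $\Im\tau_1(b)\le L<\Im\tau_2(b)$, and take $R=10\log p$. On a tame path from $b$ we have $\gamma_1\in S(R+3\log L)$, and $\gamma_2$ lies in the group $\Gamma_\infty$ of translations.

Divide $P$ into sets $P_c$ according to the class $c\in\Gamma_\infty\backslash\Psi$ of the label. If the path is tame and $b'\in P_c$, then \eqref{label} leaves $p$ possibilities for $\gamma_1$ modulo $p$. By Lemma \ref{mixing}(a) and \eqref{spread},
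\[\Pr(\text{tame}\mid b)\lesssim\sum_c p\cdot\frac{e^R}{p^3}\cdot e^{-R}\vol(P_c)\lesssim\frac n{p^2}\le p^{-\eps}.\]
Since almost all paths are tame, such points $b$ have measure $o(1)$.

Now take $R=1$. With probability $1-o(1)$ the path is tame, both ends are thick, and $\ell_2$ has length at most $\log L$. Then $\gamma_1,\gamma_2\in S(4\log L)$, so for a given $b$ there are $p^{o(1)}$ possibilities for the pair $(\gamma_1,\psi(b'))$. By \eqref{spread}, the probability that in addition $b'$ is not typical is $\lesssim p^{-\eps}$. As $b'$ has law $\mu$, the lemma follows.
\end{proof}

Let $S^*(R)$ be the set of $\gamma\in\Gamma$ for which $z_0$ can be joined to $\gamma^{-1}z_0$ by a path of length at most $R+3\log L$ on which $\hgt\le2L$. It is contained in $S(R+3\log L)$.

\begin{prop}\label{good}
Let $\rho\ge(1+\eps)(\deg j_2/\deg j_1)^{1/2}$. With probability at least $\eps/2$, a random $R$-path is \emph{good} in the following sense: its ends are typical points of the same piece, $\gamma_1\in S^*(R)$, and $\gamma_2\in S^*(\rho R)$.
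\end{prop}

\begin{proof}
By \eqref{length} and Markov's inequality, $\ell_2$ has length at most $\rho R$ with probability at least $\eps/(1+\eps)$. With probability $1-o(1)$ the path is tame and has typical ends. Any point of $\cF$ of height at most $L$ is joined to $z_0$, below that height, by a path of length at most $\log L+O(1)$. Attach such paths, suitably translated, to both ends of $\ell_1$ and $\ell_2$.
\end{proof}

\section{Volume estimates}\label{volest}

In this section $E_1$ and $E_2$ are not geometrically isogenous. We show that the labels cannot concentrate on a small set. The gonality plays no role here.

\begin{prop}\label{flat}
For every $\Omega\subset\Psi$,
\[\mu\{b\text{ thick}\mid\psi(b)\in\Omega\}\lesssim(|\Omega|/p^3)^{1/13}.\]
\end{prop}

The proof compares two rates. A potential of $C$ that is large in one box can decay only like $e^{-R}$ at distance $R$. The spectral gap, however, makes the $R$-neighborhood of a small set of boxes grow faster than $e^R$.

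\subsection{A global potential}
Give $X$ and $X'$ their own metrics of curvature $-1$, with area forms $\omega_X,\omega_{X'}$ of total area $\asymp p^3$. By the Schwarz lemma $\omega_X\le\omega$. By \cite[\S3]{BT}, we have $\omega_X\gg\omega$ on the translates of $D$, and the injectivity radius of $X$ tends to infinity with $p$. The Dirichlet integral is conformally invariant, so $\omega_X\le\omega$ implies that the spectral gap of $X$ is at least that of $\Gamma(p)\backslash\H$, and in particular at least $1/5$. The same holds for $X'$.

Let $\Theta=(p^3/h_1)[C]$ be the normalized current of integration. Its harmonic representative is
\[\alpha=a\,\omega_X+a'\omega_{X'}+\beta,\]
where $0\le a,a'\ll1$, and locally $\beta=\Re(g\,dz\wedge d\bar z')$ with $g$ holomorphic in $(z,\bar z')$. Every component of $C$ has positive genus, so adjunction gives $C^2\ge-K_{X\times X'}\cdot C\ge-O(h_1p^3)$. By Proposition \ref{degree},
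\begin{equation}\label{hodge}
-\int\beta\wedge\beta=2aa'\vol(X)^2-\frac{p^6}{h_1^2}\,C^2\ll p^6.
\end{equation}

\begin{lemma}\label{potential}
There is a $G_0$-invariant function $u:X\times X'\to[0,\infty]$ with $dd^cu=\alpha-\Theta$ and mean value $O(\log p)$.
\end{lemma}

\begin{proof}
Write $\Theta=\alpha+dd^cu_0$, where $u_0$ is upper semicontinuous of mean zero. By uniqueness $u_0$ is $G_0$-invariant. Since $\Theta\ge0$ and $\beta$ has trace zero, the Laplacian of $u_0$ is at least $-O(1)$. If $H_s$ is the heat semigroup, it follows that $u_0\le H_su_0+O(s)$. The bounded geometry and the spectral gap give, for $s\ge2$,
\[\|H_su_0\|_\infty\ll e^{-s/5}\int|u_0|\ll e^{-s/5}p^6\sup u_0.\]
Taking $s=31\log p$ gives $\sup u_0\ll\log p$. Set $u=\sup u_0-u_0$.
\end{proof}

A $G_0$-invariant object on $X\times X'$ pulls back to $\H\times\H\times\Psi$, and we denote its restriction to $\H\times\H\times\{\psi\}$ by a subscript $\psi$. Let $\omega,\omega'$ be the area forms of the two factors $\H$, and put $|\beta_\psi|=|g|\Im z\Im z'$. Define
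\[v(\psi)=\inf_{D\times D}u_\psi,\qquad w_R(\psi)=(R+1)\Big(1+\sup_{D(R+3)^2}|\beta_\psi|\Big).\]
We claim that
\begin{equation}\label{moments}
\sum_\psi v(\psi)\ll p^3\log p,\qquad\sum_\psi w_R(\psi)^2\ll e^{3R}p^3.
\end{equation}
The first bound follows from Lemma \ref{potential}. For the second, \eqref{hodge} says that $\sum_\psi\int_{\cF\times\cF}|\beta_\psi|^2\,\omega\wedge\omega'\ll p^3$. By the mean value inequality for $g$, the supremum in $w_R(\psi)$ is bounded by a constant times the $L^2$ norm of $|\beta_\psi|$ on $D(R+4)^2$. Finally, $D(R+4)$ covers each point of $\Gamma\backslash\H$ only $O(e^R)$ times.

\subsection{Local volume estimates}

\begin{lemma}\label{harnack}
There is an absolute $c>0$ such that, for all $R\ge0$ and $\psi\in\Psi$:
\begin{enumerate}
\item[(a)] $v(\gamma'\psi\gamma^{-1})\ge c\,e^{-R}v(\psi)-O(w_R(\psi))$ for all $\gamma,\gamma'\in S(R)$;
\item[(b)] $\int_{D(R)^2}\Theta_\psi\wedge\omega\ll e^{2R}(v(\psi)+w_R(\psi))$.
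\end{enumerate}
\end{lemma}

\begin{proof}
Use unit disk coordinates $\xi,\xi'$ centered at $z_0$. The form $\omega$ is a fixed positive multiple of $-dd^c\log(1-|\xi|^2)$, and $0\le-\log(1-|\xi|^2)\le R+3$ on $D(R+3)$. Also $\alpha_\psi\le O(1+|\beta_\psi|)(\omega+\omega')$. Adding to $u_\psi$ a suitable multiple of
\[2(R+3)+\log(1-|\xi|^2)+\log(1-|\xi'|^2),\]
we obtain a function $\tilde u$ on $D(R+3)^2$ with
\[u_\psi\le\tilde u\le u_\psi+O(w_R(\psi)),\qquad-dd^c\tilde u\ge\Theta_\psi\ge0.\]

(a) Let $r_0$ and $r_1=\tanh\frac{R+3}2$ be the Euclidean radii of $D$ and $D(R+3)$, and put $r=\max(|\xi|,|\xi'|)$. On each complex line through the origin, $\tilde u$ is nonnegative and superharmonic (or identically infinite), and it is at least $v(\psi)$ where $r\le r_0$. The minimum principle gives
\[\tilde u\ge v(\psi)\,\frac{\log(r_1/r)}{\log(r_1/r_0)}\qquad(r_0\le r<r_1).\]
Thus $\tilde u\gg e^{-R}v(\psi)$ on $D(R+1)^2$. This set contains $\gamma^{-1}D\times\gamma'^{-1}D$, on which the infimum of $u_\psi$ is $v(\gamma'\psi\gamma^{-1})$ by \eqref{action}.

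(b) Apply the mean value inequality on the polydisk of radius $R+2$ about a point of $D\times D$ where $u_\psi=v(\psi)$. It gives
\[\int_{D(R+1)^2}\tilde u\;\omega\wedge\omega'\ll e^{2R}(v(\psi)+w_R(\psi)).\]
Let $\chi\ge0$ be a cutoff function that equals $1$ on $D(R)^2$, is supported in $D(R+1)^2$, and has $dd^c\chi$ bounded in the hyperbolic metric. Then $\int\chi\,\Theta_\psi\wedge\omega\le-\int\tilde u\,dd^c\chi\wedge\omega$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{flat}]
We first bound the number of $\psi$ with $v(\psi)\ge M$, for $M\ge(\log p)^2$. Take $e^R=M^{1/6}$ and let $c'>0$ be a small constant. By \eqref{moments}, only $O(p^3M^{-7/6})$ labels have $w_R(\psi)\ge c'Me^{-R}$. Let $A$ be the set of the other labels with $v(\psi)\ge M$, and let $A'=S(R)\,A\,S(R)$.

By Lemma \ref{harnack}(a) we have $v\gg Me^{-R}$ on $A'$, so \eqref{moments} gives
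\[|A'|\ll p^3e^RM^{-1}\log p=o(p^3).\]
Lemma \ref{mixing}(b), applied to the indicator functions of $A$ and $A'$, gives
\[e^{2R}|A|\ll e^{2R}|A||A'|/p^3+e^{39R/32}(|A||A'|)^{1/2}.\]
The first term on the right is negligible. Hence
\[|A|\ll e^{-25R/16}|A'|\ll p^3M^{-1-3/32}\log p.\]
Since $3/32>1/12$, summing over dyadic $M$ gives $\sum_\psi v(\psi)^{13/12}\lesssim p^3$.

Now take $R=2\log L$, so that $(\tau_1(b),\tau_2(b))\in D(R)^2$ for thick $b$. By Lemma \ref{harnack}(b), the thick points with label $\psi$ have measure
\[\ll p^{-3}\int_{D(R)^2}\Theta_\psi\wedge\omega\lesssim p^{-3}(v(\psi)+w_R(\psi)).\]
Sum over $\Omega$, using H\"older's inequality for $v$, and Cauchy--Schwarz with \eqref{moments} for $w_R$.
\end{proof}

\section{Multiplicity estimates}\label{multsect}

This section is purely arithmetic. We show that few pairs of labels are related by \eqref{label} in many different ways.

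\subsection{Triples of matrices}
In this subsection $\log p\le R\le2\log p$. To a triple $(g_0,g_1,g_2)$ in $\SL_2(\Z)$ we attach the matrices $a=g_0^{-1}g_1$ and $b=g_0^{-1}g_2$, and the traces
\[t=(x,y,z)=(\tr a,\ \tr b,\ \tr a^{-1}b).\]
Put $|t|=\max(1,|x|,|y|,|z|)$ and $\Delta(t)=x^2+y^2+z^2-xyz-4$. Over any field, $\Delta(t)=0$ exactly when $a$ and $b$ have a common eigenvector over the algebraic closure. Stabilizers in $\Gamma$ of points of $\P^1(\C)$ are cyclic, so $\Delta(t)\ne0$ whenever $a$ and $b$ do not commute in $\Gamma$. We only consider $t$ with $\Delta(t)\neq0$.

The traceless matrices $a^0=a-a^{-1}$ and $b^0=b-b^{-1}$ satisfy
\[-\det(Ua^0+Vb^0)=(x^2-4)U^2+2(xy-2z)UV+(y^2-4)V^2.\]
This binary form $q_t$ has discriminant $16\Delta(t)$. Let $s(t)^2$ be the largest square dividing its three coefficients.

We use the following bound of Venkov and Pall \cite[Proposition 3.4]{ELMV}. Let $Q$ be a fixed nondegenerate integral ternary form. Let $q$ be a nondegenerate integral binary form, with coefficients at most $N$ in absolute value and with greatest common square divisor $s^2$. Then the embeddings of $(\Z^2,q)$ in $(\Z^3,Q)$ form $O_\delta(sN^\delta)$ orbits under $\SO_Q(\Z)$, for every $\delta>0$.

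Let $r(t)$ be the number of triples with traces $t$ whose members have images in $S(R)$. It vanishes unless $|t|\ll e^R$.

\begin{lemma}\label{pointwise}
We have $r(t)\lesssim s(t)\,e^R/|t|$.
\end{lemma}

\begin{proof}
The group $\SL_2(\Z)^2$ acts on triples by left and right multiplication, and its orbits correspond to conjugacy classes of pairs $(a,b)$. Given $t$, such a pair is determined by $(a^0,b^0)$, which is an embedding of $q_t$ in the lattice of traceless integer matrices with $Q=-\det$. As $\Gamma$ has finite index in $\SO_Q(\Z)$, there are $\lesssim s(t)$ orbits.

It remains to show that each orbit contributes $O(R^2e^R/|t|)$. Fix a contributing triple, and permute its members so that $|x|\ge|y|,|z|$. The triples in its orbit are $(gh,gah,gbh)$ with $g,h\in\SL_2(\Z)$. Up to sign, such a triple is determined by the points $\eta=g^{-1}z_0$ and $\zeta=hz_0$. It contributes when $\zeta$, $a\zeta$ and $b\zeta$ are all within $R$ of $\eta$. In that case
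\[m(\zeta):=\tfrac12\max\big(d(\zeta,a\zeta),d(\zeta,b\zeta)\big)\le R.\]
Two disks of radius $R$ with centers $2m$ apart meet inside a disk of radius $R-m+O(1)$. So each $\zeta$ allows $O(e^{R-m(\zeta)})$ points $\eta$. It now suffices to show that, for $m\le R+1$, there are $O(Re^m/|t|)$ points $\zeta$ with $m(\zeta)\le m$.

For such $\zeta$, the matrices $a'=h^{-1}ah$ and $b'=h^{-1}bh$ have entries $O(e^m)$. Choose $c\in\{a^0,b^0,a^0+b^0\}$ with $|\det c|\gg|t|^2$: take $c=a^0$ if $|x|\ge3$, and otherwise use $q_t\ne0$. The norm of $h^{-1}ch$ is $\asymp|\det c|^{1/2}e^{l}$, where $l$ is the distance from $\zeta$ to the axis or the fixed point of $c$. Hence $\zeta$ lies within $m-\log|t|+O(1)$ of a fixed geodesic.

Moreover, $h$ is a primitive integer solution of the linear system $ah=ha'$, $bh=hb'$. The coefficients are $O(e^R)$, and the solutions form a line because $\Delta(t)\ne0$. By Cramer's rule $h$ has entries $e^{O(R)}$, so $d(z_0,\zeta)\ll R$. The translates $hD$ are therefore disjoint subsets of a region of area $O(Re^m/|t|)$, as required.
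\end{proof}

\begin{lemma}\label{energy}
We have
\[\sum_t r(t)^2\lesssim e^{3R}\qquad\text{and}\qquad\sum_{p\,\mid\,\Delta(t)}r(t)^2\lesssim e^{3R}/p.\]
\end{lemma}

\begin{proof}
We claim that for $2\le N\ll e^R$,
\begin{equation}\label{squares}
\sum_{|x|,|y|\le N}\ \max_{|z|\le N}s(x,y,z)^2\lesssim N^2.
\end{equation}
If $x,y\in\{\pm2\}$, then $s^2\ll N$. Otherwise we may assume by symmetry that $x\ne\pm2$. For each $s$ with $s^2\mid x^2-4$, there are $\lesssim1+N/s^2$ values of $y$ with $s^2\mid y^2-4$. So these terms contribute $\lesssim\sum_{(x,s)}(s^2+N)$, and there are $\lesssim N$ pairs $(x,s)$. Write $x^2-4=ms^2$, with $0<|m|\ll N^2$. For fixed $m$ this Pell equation has $O(\log N)$ solutions with $|x|\le N$, and each has $s^2\ll N^2/|m|$. Summing over $m$ proves \eqref{squares}.

By Lemma \ref{pointwise} and \eqref{squares}, the terms with $|t|\asymp N$ contribute $\lesssim e^{2R}$ times the largest number of $z$ allowed for one pair $(x,y)$. This number is $O(N)$ in the first sum. It is $O(1+N/p)$ in the second, since $\Delta$ is a monic quadratic in $z$. Now sum over dyadic $N\ll e^R$, recalling that $e^R\ge p$.
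\end{proof}

\subsection{Multiplicity of links}

\begin{definition*}
An \emph{$R$-link} from $\psi$ to $\psi'$ is a pair $(\gamma,\gamma')\in S^*(R)^2$ with $\gamma'\psi\gamma^{-1}=\psi'$. We write $\mult_R(\psi,\psi')$ for the number of such links.
\end{definition*}

\begin{lemma}\label{cyclic}
For $R\le2\log p$, any coset of a cyclic subgroup of $\Gamma$ contains at most $L^2$ elements of $S^*(R)$.
\end{lemma}

\begin{proof}
Suppose $\gamma a^i$ and $\gamma a^j$ lie in $S^*(R)$, where $a$ has infinite order. Then $a^{-i}\gamma^{-1}z_0$ and $a^{-j}\gamma^{-1}z_0$ are joined by a path of length $O(\log p)$ on which $\hgt\le2L$. If $a$ is hyperbolic, this gives $|i-j|\ll\log p$. If $a$ is parabolic, conjugate it within $\Gamma$ to a translation. The path then lies in $\Im z\le2L$, so $|i-j|\ll L\log p$.
\end{proof}

\begin{prop}\label{links}
For $\log p\le R\le\frac32\log p$,
\[\sum_{\substack{\psi,\psi'\in\Psi\\ \mult_R(\psi,\psi')>2L^2}}\mult_R(\psi,\psi')\lesssim\frac{e^{6R}}{p^3}.\]
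\end{prop}

\begin{proof}
The elements of $S^*(R)$ have entries less than $p/2$, so $S^*(R)$ injects into $G_0$. Two different links from $\psi$ to $\psi'$ therefore differ in both coordinates.

Suppose $\mult_R(\psi,\psi')>2L^2$, and let $(g_0,g_0')$ be one of these links. Choose a second link $(g_1,g_1')$, and put $a=g_0^{-1}g_1$ and $a'=g_0'^{-1}g_1'$. The centralizers of $a$ and $a'$ in $\Gamma$ are cyclic. By Lemma \ref{cyclic}, there is a third link $(g_2,g_2')$ such that $b=g_0^{-1}g_2$ does not commute with $a$, and $b'=g_0'^{-1}g_2'$ does not commute with $a'$.

Lift $\psi,\psi'$ to $\GL_2(\F_p)$ with equal determinants. Lift the six elements to $\SL_2(\Z)$, with signs chosen so that $g_i'\psi g_i^{-1}=\psi'$ as matrices. Then
\begin{equation}\label{conj}
\psi a\psi^{-1}\equiv a',\qquad\psi b\psi^{-1}\equiv b'\pmod p.
\end{equation}
So the traces $t,t'$ of the two triples are congruent modulo $p$, and $\Delta(t)\Delta(t')\ne0$.

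The two triples and $\psi$ determine $\psi'$ and the original link. Given the triples, \eqref{conj} determines $\psi\in G$ if $p\nmid\Delta(t)$. In any case it leaves at most $p+1$ choices, because $a$ is not scalar modulo $p$. Let $\kappa(t)$ be $1$ or $p+1$ accordingly, and form $r(t)$ with radius $R+3\log L$. Each residue class contains $\lesssim(e^R/p)^3$ triples $t'$ with $r(t')\neq0$. By Cauchy--Schwarz and Lemma \ref{energy}, our sum is at most
\[\sum_{t\equiv t'}\kappa(t)r(t)r(t')\lesssim\frac{e^{3R}}{p^3}\sum_t\kappa(t)r(t)^2\lesssim\frac{e^{6R}}{p^3}.\qedhere\]
\end{proof}

\section{Proof of the Main Theorem}\label{mainsect}

\begin{proof}[Proof of Theorem \ref{main}]
We keep the notation of Section \ref{setup}. Since $\eps$ may be taken arbitrarily small, it suffices to treat large $p$ with $n\le p^{6/5-4\eps}$. By Lemma \ref{isogenous}, we need only show that $E_1$ and $E_2$ are geometrically isogenous. Suppose they are not, and define $R$ and $R'$ by
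\[e^R=p^{6/5-2\eps},\qquad R'=(1+\eps)R.\]

Apply Proposition \ref{good} with $\rho=1+\eps$. The set $W$ of points $b$ for which a random $R$-path from $b$ is good with probability at least $\eps/4$ has $\mu(W)\ge\eps/4$. All its points are thick. Let $\Omega$ be the set of their labels.

Let $b\in W$ lie in the piece $P$. By \eqref{spread}, the good paths from $b$ give $\gg e^R$ different elements $\gamma_1$. By \eqref{label}, each of them gives an $R'$-link from $\psi(b)$ to an element of $\Psi_P$. Thus
\[\sum_{\psi'\in\Psi_P}\mult_{R'}(\psi(b),\psi')\gg e^R.\]
By \eqref{small}, the terms of size at most $2L^2$ contribute at most $2L^3np^\eps=o(e^R)$. So each element of $\Omega$ contributes $\gg e^R$ to the sum in Proposition \ref{links}, taken with radius $R'$. Therefore
\[|\Omega|\lesssim\frac{e^{6R'-R}}{p^3}=p^{(5+6\eps)(6/5-2\eps)-3}\le p^{3-2\eps}.\]
Proposition \ref{flat} now gives $\mu(W)\lesssim p^{-2\eps/13}$, which contradicts $\mu(W)\ge\eps/4$.
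\end{proof}

When the heights are unequal, the spectral gap alone suffices.

\begin{proof}[Proof of Theorem \ref{main2}]
Suppose $E_1[p]\cong E_2[p]$, with $p$ large and $n\le p^{2-\eps}$. Apply Proposition \ref{good} with $R=\log p$ and $\rho=0.64$. This is allowed, since $1.01\sqrt{2/5}<0.64$.

Fix a piece $P$, an element $\gamma\in\Gamma$, and $\psi,\psi'\in\Psi_P$. Consider the event that the path is good, has both ends in $P$ with labels $\psi$ and $\psi'$, and has $\gamma_1=\gamma$. By \eqref{spread}, its probability is $\ll a_P(\psi)/(p\vol B)$. Reversing the path gives the same bound with $a_P(\psi')$, and hence with the geometric mean of the two areas.

Let $F_P$ equal $\sqrt{a_P}$ on $\Psi_P$ and $0$ elsewhere. Then $\sum_P\|F_P\|_2^2\le\vol B$, and $\|F_P\|_1^2\lesssim p^2\|F_P\|_2^2$ by \eqref{small}. Summing over all the events and using Lemma \ref{mixing}(b), we get
\[\frac\eps2\ll\frac1{p\vol B}\sum_P\sum_{\substack{\gamma_1\in S^*(R)\\ \gamma_2\in S^*(\rho R)}}\sum_\psi F_P(\psi)F_P(\gamma_2\psi\gamma_1^{-1})\lesssim p^{-0.36}+p^{1.64\cdot\frac{39}{64}-1}.\]
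Both exponents are negative, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{geometric}]
Let $B$ be the normalization of the curve. If one of the two $j$-invariants is constant, then $B$ is the quotient of a component of $X(p)$ by a subgroup of $G_0$ of order at most $p$. In this case $\gon B\gg p^2$ by \eqref{abr}.

Otherwise, choose elliptic curves over $\C(B)$ with the two given $j$-invariants. Their mod $p$ monodromy representations are projectively isomorphic and have determinant $1$. The projective isomorphism therefore becomes a true one after a quadratic twist of one curve, and Theorem \ref{main} applies.
\end{proof}

Cojocaru and Saia \cite{CS} show that the monodromy of a product of non-isogenous elliptic curves is maximal for $p$ large in terms of the genus. Because the exponent in Theorem \ref{geometric} exceeds $1$, we obtain the exact threshold in terms of the gonality:

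\begin{cor}\label{surjective}
The following holds for all sufficiently large $p$. Let $B$ be a complex curve with $\gon B<\gon X_0(p)$, and let $E_1,\dots,E_m$ be non-isotrivial elliptic curves over $\C(B)$, no two of them geometrically isogenous. Then the monodromy group of $E_1[p]\times\dots\times E_m[p]$ is $\SL_2(\F_p)^m$. The conclusion fails for $B=X_0(p)$ and a suitable $E_1$.
\end{cor}

\begin{proof}
As $B$ does not dominate $X_0(p)$, no $E_i[p]$ has monodromy in a Borel subgroup. By Dickson's classification, every other proper subgroup of $G_0$ has index $\gg p^2$. These are excluded by \eqref{abr}, since $\gon X_0(p)\le p+1$. So each $E_i[p]$ has monodromy group $\SL_2(\F_p)$.

Suppose the monodromy of $E_i[p]\times E_j[p]$ is a proper subgroup of $\SL_2(\F_p)^2$, for some $i\ne j$. By Goursat's lemma, its image in $G_0^2$ is the graph of an automorphism of $G_0$, and every such automorphism is conjugation by an element of $G$. Then $E_i[p]$ is isomorphic to the $p$-torsion of a quadratic twist of $E_j$, contrary to Theorem \ref{main}. Finally, a subgroup of a product of finite perfect groups that surjects onto each pair of factors is the whole product \cite[Lemma 5.2.2]{ribet}.

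For the last statement, take $E_1$ with the tautological $j$-invariant on $X_0(p)$.
\end{proof}

\end{document}
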